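\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\hg}{\mathfrak{h}}
\newcommand{\pg}{\mathfrak{p}}
\newcommand{\VC}{\mathcal{V}}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Local Hodge theory of Soergel bimodules in all directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the hyperbolic stalks of Soergel bimodules satisfy hard
Lefschetz and the Hodge--Riemann relations in every direction in which the
local intersection form is defined. The dominant case is a theorem of
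Williamson. For ordinary stalks, hard Lefschetz follows whenever at most one
relevant root has the wrong sign, and this bound is sharp. The same method
proves the conjecture of Elias and Williamson on relative Hodge--Riemann
relations for iterated tensor products.
\end{abstract}

\maketitle

\section{Introduction}

This paper extends the local Hodge theory of Soergel bimodules from dominant
directions to all directions. Soergel \cite[Bemerkung 7.2]{Soe} and Fiebig
\cite[Conjecture 6.2]{F} conjectured that the stalks of an indecomposable
Soergel bimodule satisfy hard Lefschetz after restriction to any regular line
in the reflection representation. Williamson \cite{W} proved this, together
with Hodge--Riemann relations, for dominant lines. He also found a
counterexample in type $A_3$ for a non-dominant line.

We show that the conjecture becomes true, for every Coxeter system, once the
stalk is replaced by a lattice between the costalk and the stalk, which we
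call the hyperbolic stalk. For dominant lines it is a shift of the stalk.
Comparing the two lattices then gives information about the stalk itself in
every direction.

\subsection{The geometric picture}
Let $\mathbb{C}^*$ act on a projective variety with an isolated fixed point
$x$. If $x$ is attractive, the quotient of a punctured neighbourhood is
projective, and its Hodge theory governs the stalk at $x$ of the intersection
cohomology sheaf \cite[Chapter 14]{BL}. If the weights have both signs this
argument is lost. The natural substitute for the stalk is then Braden's
hyperbolic localisation \cite{B}. At a smooth point it is generated by the
product of the negative weights, and the sign of the self-pairing of this
generator alternates with its degree. Our main theorem says that this rule of
signs persists at singular points.

The proof is global. Weight the equivariant intersection pairing by
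$e^{\tau\omega}$, where $\omega$ is an equivariant ample class. As
$\tau\to0$ one sees the usual Hodge--Riemann relations. As $\tau\to\infty$
the localisation formula separates the fixed points. We show that the
Hodge--Riemann relations hold for every $\tau>0$ and survive in the limit.
The geometry is only motivation; no variety appears in the proofs.

\subsection{Results}
Let $(W,S)$ be a Coxeter system and $\hg$ the real reflection faithful
representation of \cite[\S3.2]{W}. Let $R=S(\hg^*)$ with $\deg\hg^*=2$, and
let $\alpha_t$ be the positive root of a reflection $t$. We write $B(y)$ for
the indecomposable self-dual Soergel bimodule indexed by $y\in W$. A Soergel
bimodule $B$ has a costalk and a stalk $B_x^!\subset B_x$ at each $x\in W$,
and an intersection form on $B$ induces a local intersection form
$\la-,-\ra^x$ on $B_x$, with values in rational functions
(see \S\ref{sec:recall}).

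For $\g\in\hg$ and a graded free left $R$-module $M$ of finite rank, let
$M|_\g$ be the fibre of $M$ at $\g$. Its \emph{degree filtration} $F_i$ is
the image of $\bigoplus_{j\le i}M^j$.

Consider a finite dimensional real vector space with a finite increasing
filtration $(F_i)_{i\in n+2\ZM}$ and a symmetric form $q$. We say that it
satisfies \emph{hard Lefschetz} if $q$ is non-degenerate on every $F_i$. It
satisfies $HR(n)$ if, in addition,
\[
(-1)^{(n+i)/2}q\ \text{ is positive definite on }\
P_i:=F_i\cap F_{i-2}^\perp\quad\text{for all } i.
\]
For $M|_\g$ these are the conditions of \cite[\S\S4.1--4.2]{W} on the
restriction $N=\RM[z]\otimes_RM$ of $M$ to the line through $\g$. Indeed,
setting $z=1$ identifies $N^i$ and its Lefschetz form with $F_i$ and $q$.

Put $\beta_{x,t}=\alpha_t$ if $tx>x$ and $\beta_{x,t}=-\alpha_t$ if $tx<x$.
Call $\g$ \emph{regular at $x$} (for $B$) if $\la\alpha_t,\g\ra\ne0$ whenever
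$B_{tx}\neq0$. For such $\g$ the \emph{hyperbolic stalk} is
\[
B_x^\g:=\{\,b\in B_x\mid f_+b\in B_x^!\,\},\qquad
f_+:=\prod_{t\,:\;B_{tx}\ne0,\ \la\beta_{x,t},\g\ra>0}\beta_{x,t}.
\]

\begin{thm}[Local hard Lefschetz and Hodge--Riemann]\label{local}
Let $x\le y$ and $B=B(y)$. Let $\g\in\hg$ satisfy $\la\alpha_t,\g\ra\neq0$
for all reflections $t$ with $tx\le y$. Then $B_x^\g$ is graded free, and
$B_x^\g|_\g$ with the local intersection form satisfies $HR(\ell(y))$.
\end{thm}

The range of $\g$ is the largest possible, because the local intersection
form on $B_x$ has a pole along each excluded hyperplane (Lemma \ref{loc}). If
$\g$ is dominant then $B_x^\g=p_xB_x$, where $p_x=\prod_{tx<x}\alpha_t$. In
this case the theorem is \cite[Theorems 1.1 and 1.2]{W}, and the degree of
$p_x$ accounts for the sign $(-1)^{\ell(x)}$ found there.

For the ordinary stalk only some of the roots matter. With $P_{x,y}$ the
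Kazhdan--Lusztig polynomial, set
\[
\Psi_{x,y}:=\{\,\alpha_t\mid tx>x,\ 0<P_{tx,y}(1)<P_{x,y}(1)\,\}.
\]

\begin{thm}[Ordinary stalks]\label{ordinary}
Keep the hypotheses of Theorem \ref{local}. Let $n_+$ and $n_-$ be the numbers
of roots in $\Psi_{x,y}$ which are positive and negative on $\g$, and put
$m=\min(n_+,n_-)$. Equip $B_x|_\g$ with the local intersection form $q$.
\begin{enumerate}
\item If $m=0$, then one of $\pm q$ satisfies $HR(\ell(y))$.
\item If $m=1$, then hard Lefschetz holds, but neither of $\pm q$ satisfies
$HR(\ell(y))$.
\item If $m\ge1$, then $F_i\cap F_{i+2m-2}^\perp=0$ for all $i$.
\end{enumerate}
\end{thm}

Thus the original conjecture holds for $m\le1$, and in general it fails by at
most $m-1$ steps of the filtration. Williamson's counterexample has $m=2$
(see \S\ref{sec:example}), so the bound $m\le1$ cannot be improved.

Both theorems come from a global statement with no hypothesis on $\g$. Fix
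$y_1,\dots,y_k\in W$ and regular dominant $\lambda_1,\dots,\lambda_k\in\hg^*$,
and put
\begin{equation}\label{product}
B=B(y_1)\otimes_R\dots\otimes_RB(y_k),\qquad n=\ell(y_1)+\dots+\ell(y_k).
\end{equation}
We let $\lambda_j$ act on $B$ by right multiplication on the $j$th factor.

\begin{thm}[Equivariant Hodge--Riemann]\label{equivariant}
For every $\g\in\hg$, the space $B|_\g$ with the form
$\la e^{\lambda_1+\dots+\lambda_k}-,-\ra$ satisfies $HR(n)$.
\end{thm}

For $k=1$ and $\g=0$ this is equivalent to the Hodge--Riemann relations of
\cite{EW}. Theorem \ref{local} also extends to the products \eqref{product},
and has a version for singular $\g$; see Theorem \ref{general}.

The argument applies equally to the graded multiplicity space
$H_w^\bullet(B)$ of $B(w)$ in the perverse cohomology of $B$.

\begin{thm}[Relative Hodge--Riemann]\label{relative}
Let $w\in W$ and $\eta=\lambda_1+\dots+\lambda_{k-1}$. For all $j\ge0$ the map
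$\eta^j:H^{-j}_w(B)\to H^j_w(B)$ is an isomorphism, and the form
$\la\eta^j-,-\ra$ is $(-1)^{(n-\ell(w)-j)/2}$-definite on the kernel of
$\eta^{j+1}$ in $H_w^{-j}(B)$.
\end{thm}

This is \cite[Conjecture 3.4]{EWrel}, in the stronger form proposed there
immediately afterwards. Elias and Williamson proved the case $k=2$, which we
use, and left the general case open even for Bott--Samelson bimodules. We know
of no earlier proof for arbitrary Coxeter systems.

\subsection{Relation to earlier work}
From \cite{W} we use the foundations on local forms and one factorisation of
the Lefschetz operator (Theorem \ref{factor} below). We use neither its main
theorem nor its theory of $\mathbb{P}^1$-sheaves, so the dominant case
receives a different proof. Theorem \ref{equivariant} offers a formulation of
the Hodge--Riemann relations in equivariant cohomology, the lack of which is
remarked on in \cite{Wsurvey}.

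Hyperbolic stalks are the subquotients of Gobet's twisted support filtrations
\cite{G}, and their freeness is due to him. We include a short proof of the
version we need. On the geometric side, hard Lefschetz and hyperbolic
localisation have been used to study Jantzen filtrations by Fujita and
Hernandez \cite{FH}. Closest in spirit to Theorem \ref{local} is the work of
Droschl \cite{D}, who compares two opposite hyperbolic restrictions on spaces
of type $A$ quiver representations. These arguments need an underlying
variety. For Weyl groups and attractive $\g$, Theorem \ref{ordinary}(1) is the
situation of \cite{BL}.

The main new step is Proposition \ref{flow}. The weak Lefschetz substitute of
\cite{EW,W} requires the whole Lefschetz operator to factor as $d^*d$. We
only require this of the direction in which it is deformed, much as in the
Nakai--Moishezon criterion. Our limit lemma is an elementary case of Schmid's
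nilpotent orbit theorem \cite{S}, and we prove it by a computation familiar
from the Toda lattice \cite{M}.

\subsection{The Jantzen filtration}
Suppose that $W$ is a Weyl group. By work of Soergel and K\"ubel, explained in
\cite[\S\S1.5--1.6]{W}, hard Lefschetz for the stalks at $x$ means that the
Jantzen filtration in direction $\g$ of the corresponding Verma module is the
filtration by degree. Read through this dictionary, Theorem \ref{ordinary}
says that the Jantzen filtration is the usual one whenever $\g$ is regular and
at most one root $\alpha_t$ with $tx>x$ is negative on $\g$. Nothing below
depends on this remark.

\subsection{Structure of the paper}
\begin{description}
\item[\S\ref{sec:notation}] Notation and facts about roots.
\item[\S\ref{sec:algebra}] Linear algebra: the weak Lefschetz substitute and
the limit lemma.
\item[\S\ref{sec:bimodules}] The results on Soergel bimodules that we quote,
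and the basic properties of hyperbolic stalks.
\item[\S\ref{sec:proof}] Proofs of the four theorems.
\item[\S\ref{sec:example}] Williamson's counterexample revisited.
\end{description}

\section{Notation}\label{sec:notation}

Shifts are normalised by $M[j]^i=M^{i+j}$, and tensor products over $R$ are
written by juxtaposition. Bimodules are regarded as left $R$-modules unless we
say otherwise. In particular $M_\pg=R_\pg\otimes_RM$ for a prime $\pg$. We
write $Q$ for $R$ with all roots inverted. The bimodule $R(w)$ is $R$ with
right action twisted by $w$.

An element $\g\in\hg$ is \emph{regular} if no root vanishes on it. Such
elements are dense, as there are countably many roots. An element of $\hg^*$
is \emph{regular dominant} if it is positive on the simple coroots.

The root $w^{-1}\beta_{w,t}$ is positive, and $\beta_{tw,t}=-\beta_{w,t}$. For
$\mu\in\hg^*$ we have
\begin{equation}\label{edge}
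w\mu-tw\mu=\la\mu,w^{-1}\beta_{w,t}^\vee\ra\,\beta_{w,t}.
\end{equation}
The coefficient is positive if $\mu$ is regular dominant. Since $\hg$ is
reflection faithful, only $1$ and $t$ fix $\ker\alpha_t$ pointwise.

\section{Algebra around the weighted form}\label{sec:algebra}

\subsection{Hodge--Riemann}\label{sec:HR}
Put $\e_i=(-1)^{(n+i)/2}$. The condition $HR(n)$ says that the filtration has
an orthogonal splitting $V=\bigoplus P_i$ with $\e_iq$ positive definite on
$P_i$. We use the following consequences freely.
\begin{itemize}
\item An orthogonal direct sum of filtered spaces satisfies $HR(n)$ if and
only if each summand does.
\item The tensor product of spaces satisfying $HR(n)$ and $HR(n')$ satisfies
$HR(n+n')$. Replacing $q$ by $-q$ changes $n$ by $2$.
\item Given hard Lefschetz, $HR(n)$ is a condition on the signatures of
$q|_{F_i}$. Hence it is open in the pair $(F,q)$, and along a path it can only
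be lost where hard Lefschetz fails.
\end{itemize}

\begin{lem}\label{graded}
Let $H$ be a finite dimensional graded space, concentrated in degrees
$n+2\ZM$, with a graded non-degenerate symmetric form. Let $L$ be self-adjoint
of degree $2$. The following are equivalent:
\begin{enumerate}
\item for all $j\ge0$ the map $L^j:H^{-j}\to H^j$ is bijective, and
$\la L^j-,-\ra$ is $\e_{-j}$-definite on $H^{-j}\cap\ker L^{j+1}$;
\item $H$, filtered by $F_i=H^{\le i}$, satisfies $HR(n)$ for the form
$\la e^L-,-\ra$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume (1). Then $H$ is an orthogonal sum of strings $v,Lv,\dots,L^jv$ with
$v\in H^{-j}$ primitive and $\la L^jv,v\ra=\e_{-j}$. On such a string the Gram
matrix of $\la e^L-,-\ra$ is
\[
\e_{-j}\bigl(1/(j-a-b)!\bigr)_{0\le a,b\le j},
\]
where $1/r!=0$ for $r<0$. Omit the sign and multiply row $a$ by $(j-a)!$. The
$(a,b)$ entry becomes a monic polynomial of degree $b$ evaluated at $j-a$. By
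Vandermonde's formula the leading minor of size $r$ has sign
$(-1)^{r(r-1)/2}$. So Gram--Schmidt orthogonalisation gives the sign
$\e_{-j}(-1)^a=\e_{-j+2a}$ in degree $-j+2a$, which is (2).

Assume (2) and let $v\in H^{-j}$. If $L^jv=0$ then $\la e^Lv,F_{-j}\ra=0$, so
$v=0$. As $\dim H^{-j}=\dim H^j$, the map $L^j$ is bijective. If $L^{j+1}v=0$
then $v\in P_{-j}$ and $\la e^Lv,v\ra=\la L^jv,v\ra/j!$. This gives (1).
\end{proof}

\subsection{Weak Lefschetz}
Given a form $q$ and a self-adjoint operator $L$, write
$q_\tau=q(e^{\tau L}-,-)$.

\begin{prop}\label{flow}
Let $(V,F,q)$ and $(V',F',q')$ be filtered spaces with symmetric forms and
self-adjoint operators $L$ and $L'$. Let $d:V\to V'$ and $d^*:V'\to V$ be
adjoint maps such that, for some $a\in\RM$,
\[
dF_i\subset F'_{i+1},\qquad d^*F'_{i-1}\subset F_i,\qquad dL=L'd,\qquad
d^*d=L-a.
\]
Suppose that $q'_\tau$ satisfies $HR(n-1)$ for all $\tau>0$, and that $q_\tau$
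satisfies $HR(n)$ for all sufficiently small $\tau>0$. Then $q_\tau$ satisfies
$HR(n)$ for all $\tau>0$.
\end{prop}

\begin{proof}
Subtracting $a$ from $L$ and $L'$ multiplies the forms by a positive scalar,
so assume $a=0$. Suppose that $\sigma>0$ is the first parameter at which
$HR(n)$ fails. Then $q_\sigma$ is degenerate on some $F_i$. Take $i$ minimal
and choose $0\ne v\in F_i$ with $q_\sigma(v,F_i)=0$.

For $\tau$ near $\sigma$ the form $q_\tau$ is non-degenerate on $F_{i-2}$. Let
$v_\tau\in v+F_{i-2}$ be $q_\tau$-orthogonal to $F_{i-2}$. It depends smoothly
on $\tau$, and $v_\sigma=v$. The function
\[
\phi(\tau)=\e_i\,q_\tau(v_\tau,v_\tau)
\]
is non-negative for $\tau<\sigma$ and vanishes at $\sigma$. Hence
$\dot\phi(\sigma)\le0$. Since $\dot v_\sigma\in F_i$ is $q_\sigma$-orthogonal
to $v$, we have
\[
\dot\phi(\sigma)=\e_i\,q_\sigma(Lv,v)=\e_i\,q'_\sigma(dv,dv).
\]

Now $dv\in F'_{i+1}$ and
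$q'_\sigma(dv,F'_{i-1})=q_\sigma(v,d^*F'_{i-1})=0$. So $dv$ lies in the
subspace $P'_{i+1}$ for $q'_\sigma$, on which $q'_\sigma$ is definite of sign
$(-1)^{((n-1)+(i+1))/2}=\e_i$. Therefore $\dot\phi(\sigma)\le0$ forces $dv=0$,
and so $Lv=0$. But then $q_\tau(v,F_i)=q_\sigma(v,F_i)=0$ for every $\tau$,
contradicting the hypothesis for small $\tau$.
\end{proof}

\subsection{The limit lemma}
Suppose that $L$ is self-adjoint with real eigenvalues. Its generalised
eigenspaces $V_c$ are mutually orthogonal for every $q_\tau$. Put
$V_{\le c}=\bigoplus_{c'\le c}V_{c'}$, and define $V_{<c}$ similarly. We
filter $V_c=V_{\le c}/V_{<c}$ by the images of $F_i\cap V_{\le c}$.

\begin{prop}\label{limit}
Suppose also that $LF_i\subset F_{i+2}$ for all $i$, and that $(V,F,q_\tau)$
satisfies $HR(n)$ for all $\tau>0$. Then each $V_c$ satisfies $HR(n)$ for
$q_\tau$ when $\tau\gg0$.
\end{prop}

\begin{proof}
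Put $g=g_\tau=e^{\tau L/2}$. Since $q_\tau=q(g-,g-)$, the triple $(V,gF,q)$
satisfies $HR(n)$. Let $V=\bigoplus P_i$ be its orthogonal splitting, and let
$\pi_i$ be the $q$-orthogonal projector onto $gF_i$. The involution
\[
C=\sum_i\e_i(\pi_i-\pi_{i-2})
\]
defines an inner product $h_\tau=q(C-,-)$. We write $\|\cdot\|_\tau$ for the
associated Hilbert--Schmidt norm.

\emph{Step 1: the inner products $h_\tau$ vary at most polynomially.}
Let $A_i=(1-\pi_i)L\pi_i$, and let $A_i^*=\pi_iL(1-\pi_i)$ be its
$q$-adjoint. Differentiating $\pi_igv=gv$ for $v\in F_i$ gives
$\dot\pi_i\pi_i=\frac12A_i$. Adding the adjoint identity gives
\[
\dot\pi_i=\tfrac12(A_i+A_i^*).
\]
Because $LgF_j\subset gF_{j+2}$, the map $A_i$ sends $P_i$ to $P_{i+2}$ and
kills the other $P_j$. As $\e_{i+2}=-\e_i$, the $h_\tau$-adjoint of $A_i$ is
$-A_i^*$.

Let $\Delta_i(\tau)\neq0$ be the determinant of $q_\tau$ in a fixed basis of
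$F_i$. Then $\frac{d}{d\tau}\log|\Delta_i|=\tr(\pi_iL)$, and so
\[
\frac{d^2}{d\tau^2}\log|\Delta_i|=\tr(\dot\pi_iL)=\tr(A_i^*A_i)
=-\|A_i\|_\tau^2.
\]
On the other hand, $\Delta_i$ is a finite sum of terms $e^{a\tau}p(\tau)$ with
$a$ real and $p$ a polynomial. Factoring out the term with the largest $a$
shows that the left hand side is $O(\tau^{-2})$ as $\tau\to\infty$. Hence
$\|A_i\|_\tau=O(\tau^{-1})$.

Since $\dot C=\sum_i\e_i(A_i+A_i^*)$, there is a constant $K$ such that, for
all $\tau\ge1$ and $v\in V$,
\[
|\dot h_\tau(v,v)|=|h_\tau(\dot Cv,Cv)|\le\frac K\tau\,h_\tau(v,v).
\]
Integrating, we get $\tau^{-K}h_1\le h_\tau\le\tau^Kh_1$ for $\tau\ge1$.

\emph{Step 2: passage to the eigenspaces.}
Choose a basis $(v_j)$ adapted to both filtrations $F_i$ and $V_{\le c}$. Let
$\bar v_j$ be the non-zero component of $v_j$ with the largest eigenvalue, and
define $u\in GL(V)$ by $uv_j=\bar v_j$. Then $G=uF$ is the direct sum of the
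given filtrations on the $V_c$, and $(u-1)V_c\subset V_{<c}$ for all $c$.

It follows that $gug^{-1}-1$ decays exponentially in any fixed norm. By Step
1, $\|gug^{-1}-1\|_\tau\to0$. In an $h_\tau$-orthonormal basis adapted to the
$P_i$, the triple $(V,gF,q)$ is independent of $\tau$. By openness, the
filtration $(gug^{-1})gF=gG$ satisfies $HR(n)$ for $q$ when $\tau\gg0$.
Equivalently, $(V,G,q_\tau)$ satisfies $HR(n)$. This space is the orthogonal
direct sum of the filtered spaces $V_c$.
\end{proof}

\section{Soergel bimodule background}\label{sec:bimodules}

\subsection{Stalks and forms}\label{sec:recall}
We follow the conventions of \cite[\S6]{W}, where the facts in this subsection
may be found. Let $B$ be a Soergel bimodule. Its stalk $B_x$ is the largest
quotient on which $br=x(r)b$ for all $r\in R$. The set
$\supp B=\{x\mid B_x\ne0\}$ is finite, and $b\mapsto(b_x)$ embeds $B$ in
$\bigoplus_xB_x$. This embedding is an isomorphism over $Q$.

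For $Y\subset W$ let $B_Y^!$ consist of those $b$ with $b_w=0$ for
$w\notin Y$. We view the costalk $B_x^!=B^!_{\{x\}}$ as a submodule of $B_x$.
The modules $B$, $B_x$ and $B_x^!$ are graded free. By Soergel's conjecture,
$\rk B(y)_x=P_{x,y}(1)$, which is non-zero exactly when $x\le y$. By
\cite[Satz 6.6]{Soe} (see also \cite[\S7.5]{W}),
\begin{equation}\label{px}
B_x^!\subset p_xB_x,\qquad p_x=\prod_{tx<x}\alpha_t.
\end{equation}

An \emph{invariant form} on $B$ is a graded symmetric $R$-valued form which is
bilinear for the left action, and for which the right action is self-adjoint.
Each $B(y)$ has a non-degenerate invariant form, its intersection form. Tensor
products carry the forms
\[
\la b\otimes c,b'\otimes c'\ra=\la b\,\la c,c'\ra,b'\ra,
\]
and taking adjoints commutes with tensor products of morphisms. A
non-degenerate invariant form decomposes as
$\la b,b'\ra=\sum_x\la b_x,b'_x\ra^x$, and $B_x^!$ is the lattice dual to
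$B_x$ under the $Q$-valued form $\la-,-\ra^x$.

\subsection{Hodge theoretic input}
The papers \cite{EW,EWrel} use the opposite convention for left and right. We
translate by exchanging the two actions. In this subsection $\lambda$ is
regular dominant.

\begin{thm}[{\cite[Theorems 1.1, 1.3, 1.4]{EW}}]\label{EW}
There are no non-zero morphisms $B(u)\to B(u')$ of negative degree. Those of
degree zero vanish if $u\neq u'$ and are scalars if $u=u'$. The graded space
$B(y)|_0$, with right multiplication by $\lambda$, satisfies Lemma
\ref{graded}(1) with $n=\ell(y)$.
\end{thm}

\begin{thm}[{\cite[Proposition 7.14]{W}}]\label{factor}
For each $y\in W$ there are a Soergel bimodule $B'$ with a non-degenerate
invariant form, and a morphism $d:B(y)\to B'$ of degree $1$, such that
\[
d^*d(b)=b\lambda-(y\lambda)b.
\]
Moreover $B'$ is an orthogonal sum of copies of bimodules $B(u)$, with $u<y$
and $\ell(y)-\ell(u)$ odd, each carrying $(-1)^{(\ell(y)-1-\ell(u))/2}$ times
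its intersection form.
\end{thm}

The hypothesis on $\lambda$ in \cite{W} holds for regular dominant $\lambda$
by \cite[(3.1)]{W}. The signs express that $B'$ is ``positively polarised'':
for $y\neq1$ the bimodule constructed there has a summand indexed by an
element of length $\ell(y)-1$.

Every Soergel bimodule $B$ has a functorial perverse filtration. It splits,
and its associated graded is $\bigoplus_{i,w}H_w^i(B)\otimes B(w)[-i]$. A
morphism of degree $j$ induces a map of degree $j$ on each multiplicity space
$H_w^\bullet(B)$. Left and right multiplication by $\hg^*$ induce zero. An
invariant form on $B$ induces a graded form on $H_w^\bullet(B)$, which is
non-degenerate if the original one is. See \cite[\S\S2.2 and 2.4]{EWrel}.

\begin{thm}[{\cite[Theorem 3.3]{EWrel}}]\label{RHR}
The space $H_u^\bullet(B(y_1)B(y_2))$, with the operator induced by
multiplication by $\lambda$ between the two factors, satisfies Lemma
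\ref{graded}(1) with $n=\ell(y_1)+\ell(y_2)-\ell(u)$.
\end{thm}

\subsection{Localisation in codimension one}

\begin{lem}\label{loc}
Let $B$ be a Soergel bimodule and $\pg\subset R$ a prime of height one. If
$\pg$ contains no root, then $B_\pg=\bigoplus_x(B_x^!)_\pg$ and
$(B_x^!)_\pg=(B_x)_\pg$. If $\pg=(\alpha_t)$, then:
\begin{enumerate}
\item $B_\pg$ is the direct sum of the $(B^!_{\{x,tx\}})_\pg$, over the cosets
$\{x,tx\}$;
\item $(B_x/B_x^!)_\pg$ is killed by $\alpha_t$, and vanishes if $B_{tx}=0$;
\item its length is $\rk B_w$, where $w$ is the larger of $x$ and $tx$.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement holds because $Q\subset R_\pg$. Now let $\pg=(\alpha_t)$,
and let $I_w\subset R_\pg\otimes_\RM R$ be the ideal generated by all
$1\otimes\mu-w\mu\otimes1$ with $\mu\in\hg^*$. If $w\notin\{x,tx\}$ then
$wx^{-1}$ does not fix $\ker\alpha_t$ pointwise. So some $x\mu-w\mu$ is a unit
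of $R_\pg$, and $I_x$ and $I_w$ are comaximal. The Chinese remainder theorem
gives (1).

The summand $M$ for $\{x,tx\}$ surjects onto $(B_x)_\pg$ and onto
$(B_{tx})_\pg$. Hence
\[
(B_x/B_x^!)_\pg\cong M/(B_x^!\oplus B_{tx}^!)_\pg\cong(B_{tx}/B^!_{tx})_\pg.
\]
Choose $\mu$ with $x\mu-tx\mu=\alpha_t$. For $b\in M$, the element
$b\mu-(tx\mu)b$ is supported at $x$ and has component $\alpha_tb_x$. This
proves (2). By (2) and \eqref{px} we have $(B_w^!)_\pg=\alpha_t(B_w)_\pg$ for
the larger element $w$, which proves (3).
\end{proof}

A free lattice is the intersection of its localisations at primes of height
one. So the product of the $\alpha_t$ with $B_{tx}\ne0$ kills $B_x/B_x^!$. If
$\g$ is regular at $x$, it follows that $\la-,-\ra^x$ is defined and
non-degenerate at $\g$.

Likewise $B_x^\g=B_x\cap f_+^{-1}B_x^!$ is the intersection of its
localisations at primes of height one, and these are
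\begin{equation}\label{hyploc}
(B_x^\g)_\pg=\begin{cases}
(B_x^!)_\pg&\text{if }\pg=(\alpha_t)\text{ with }\la\beta_{x,t},\g\ra<0,\\
(B_x)_\pg&\text{otherwise.}\end{cases}
\end{equation}
For dominant regular $\g$ this gives $B_x^\g=p_xB_x$.

\subsection{Hyperbolic stalks}
Let $\g$ be regular and let $X\supset\supp B$ be finite. Call a total order
$\preceq$ on $X$ \emph{$\g$-admissible} if $w\prec tw$ whenever $w,tw\in X$
and $\la\beta_{w,t},\g\ra>0$.

\begin{prop}[cf.\ \cite{G}]\label{free}
Each $B_w^\g$ is graded free. For every $\g$-admissible order, $b\mapsto b_w$
induces an isomorphism $B^!_{\succeq w}/B^!_{\succ w}\cong B_w^\g$.
\end{prop}

\begin{proof}
Let $L_w\subset B_w$ be the image of $B^!_{\succeq w}$, so that
$L_w\cong B^!_{\succeq w}/B^!_{\succ w}$. By Lemma \ref{loc} and
\eqref{hyploc}, $L_w$ and $B_w^\g$ have the same localisations at primes of
height one. Hence $L_w\subset B_w^\g$, with equality if $L_w$ is free.

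Suppose that all $L_w$ are free for one choice of $(X,\preceq)$. Then
$\dim B^i=\sum_w\dim(B_w^\g)^i$ for all $i$. For any other choice we still
have $\dim B^i=\sum_w\dim L_w^i$, so again $L_w=B_w^\g$. It therefore suffices
to prove freeness for one admissible order. Freeness holds for $B=R$ and
passes to shifts, direct sums and summands. It remains to pass from $B$ to
$BB(s)=B\otimes_{R^s}R[1]$, for $s\in S$.

Enlarge $X$ so that $Xs=X$. Choose $\mu\in\hg^*$ vanishing on $\alpha_s^\vee$
and positive on the other simple coroots. The coefficient in \eqref{edge} is
then positive unless $tw=ws$. Order the cosets $\{w,ws\}$ by decreasing
$\la w\mu,\g\ra$, breaking ties arbitrarily, and order each coset as
admissibility requires. This gives an admissible order in which $w$ and $ws$
are always adjacent.

Thus $B$ has a filtration by sub-bimodules whose subquotients $M$ are free as
left modules and are supported on the successive cosets $\{w,ws\}$. On such an
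$M$ we have $br=w(r)b$ for $r\in R^s$. So $M\otimes_{R^s}R$ is a direct sum of
shifts of $R(w)\otimes_{R^s}R$. The latter is an extension of shifts of $R(w)$
and $R(ws)$, in either order.

Since $-\otimes_{R^s}R$ is exact, $BB(s)$ has a filtration whose subquotients
are sums of shifts of the $R(w)$, in the order $\preceq$. As these are torsion
free, it is the filtration by support. Hence the modules $L_w$ for $BB(s)$ are
free.
\end{proof}

\section{Proof}\label{sec:proof}

\subsection{Outline of the proof}
We first prove Theorems \ref{equivariant} and \ref{relative} together. The
Hodge--Riemann relations are checked when $\lambda_1$ is small, and
Proposition \ref{flow} then allows $\lambda_1$ to grow. Letting $\lambda_k$
tend to infinity gives Theorem \ref{local}. Finally, Theorem \ref{ordinary}
follows by comparing two degree filtrations.

\subsection{The global and relative statements}
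Let $\VC$ be one of the following functors to filtered vector spaces:
\begin{itemize}
\item $B\mapsto B|_\g$, for a fixed $\g\in\hg$; in this case put $n_0=0$;
\item $B\mapsto H_w^\bullet(B)$, filtered by degree, for a fixed $w\in W$; in
this case put $n_0=\ell(w)$.
\end{itemize}
Both are $\RM$-linear and compatible with shifts, and a morphism of degree $j$
maps $F_i$ into $F_{i+j}$. An invariant form on $B$ induces a form on
$\VC(B)$. This depends linearly on the given form, and is compatible with
adjoints and direct sums. Left multiplication by an element of $\hg^*$ acts on
$\VC(B)$ as a scalar.

\begin{thm}\label{both}
For $B$ as in \eqref{product}, the space $\VC(B)$ with the form
$\la e^{\lambda_1+\dots+\lambda_k}-,-\ra$ satisfies $HR(n-n_0)$.
\end{thm}

For the first functor this is Theorem \ref{equivariant}. For the second,
$\lambda_k$ acts as zero, and Lemma \ref{graded} gives Theorem \ref{relative}.

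\begin{proof}
We use induction on $k$ and, for fixed $k$, on $\ell(y_1)$. Put
$\Lambda=\lambda_2+\dots+\lambda_k$ and
\[
q_\tau=\la e^{\tau\lambda_1+\Lambda}-,-\ra.
\]
The operators $\lambda_j$ commute and are self-adjoint.

\emph{Step 1: small $\tau$, for $k=1$.}
The space $H_w^\bullet(B(y_1))$ is zero unless $w=y_1$. In that case it is a
positive definite line in degree $0$, and there is nothing to prove.

For the first functor, choose a homogeneous basis $e_a$ of $B(y_1)$, of
degrees $i_a$. The function $\la e_a\lambda_1^j,e_b\ra$ on $\hg$ is
homogeneous of polynomial degree $j+(i_a+i_b)/2$. Hence
\[
q_\tau(\tau^{i_a/2}e_a,\tau^{i_b/2}e_b)=\la e^{\lambda_1}e_a,e_b\ra(\tau\g).
\]
As $\tau\to0$ this tends to the Gram matrix of $\la e^{\lambda_1}-,-\ra$ on
$B(y_1)|_0$. That form satisfies $HR(n)$ by Theorem \ref{EW} and Lemma
\ref{graded}. By openness, so does $q_\tau$ for small $\tau>0$.

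\emph{Step 2: small $\tau$, for $k\ge2$.}
Write $B=ED$, where $E=B(y_1)B(y_2)$ and $D=B(y_3)\cdots B(y_k)$. Split the
perverse filtration of $E$:
\[
E=\bigoplus_iE_i,\qquad E_i=\bigoplus_uH_u^i(E)\otimes B(u)[-i].
\]
Let $\kappa_\tau$ be the bimodule automorphism of $E$ which is $\tau^{i/2}$ on
$E_i$. By Theorem \ref{EW}, the component $E_i\to E_j$ of $\lambda_1$ vanishes
for $j>i+2$, and $\la E_i,E_j\ra=0$ for $i+j<0$. Therefore the operator and
the form
\[
\kappa_\tau^{-1}(\tau\lambda_1)\kappa_\tau\qquad\text{and}\qquad
\la\kappa_\tau-,\kappa_\tau-\ra
\]
converge as $\tau\to0$. The limits consist of the components with $j=i+2$ and
with $i+j=0$ respectively. By Theorem \ref{EW} again, they preserve the
decomposition according to $u$. They are the operator induced by $\lambda_1$
on $H_u^\bullet(E)$, and the tensor product of the form on $H_u^\bullet(E)$
with the intersection form on $B(u)$.

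The automorphism $\kappa_\tau\otimes1$ of $B$ has degree zero and commutes
with $\Lambda$. So it preserves the filtration on $\VC(B)$, and the pullback
of $q_\tau$ along it converges to the form on
\[
\VC(B)=\bigoplus_u\Bigl(H_u^\bullet(E),\la e^{\lambda_1}-,-\ra\Bigr)
\otimes\Bigl(\VC(B(u)D),\la e^{\Lambda}-,-\ra\Bigr).
\]
The first factor satisfies $HR(\ell(y_1)+\ell(y_2)-\ell(u))$, by Theorem
\ref{RHR} and Lemma \ref{graded}. The second satisfies
$HR(\ell(u)+\ell(y_3)+\dots+\ell(y_k)-n_0)$, by induction on $k$. Hence the
limit satisfies $HR(n-n_0)$, and so does $q_\tau$ for small $\tau>0$.

\emph{Step 3: all $\tau$.}
Apply Theorem \ref{factor} to $y_1$ and $\lambda_1$, and tensor with the
identity of $D'=B(y_2)\cdots B(y_k)$. We obtain adjoint maps of degree $1$,
\[
d:\VC(B)\to\VC(B'D'),\qquad d^*:\VC(B'D')\to\VC(B).
\]
They commute with every $\lambda_j$, and so remain adjoint for the forms
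$\la e^\Lambda-,-\ra$. Moreover $d^*d-\lambda_1$ is a scalar, since it is left
multiplication by $-y_1\lambda_1$.

Let $u<y_1$ and $\tau>0$. By induction on $\ell(y_1)$, the form
$\la e^{\tau\lambda_1+\Lambda}-,-\ra$ on $\VC(B(u)D')$ satisfies
$HR(n-n_0-\ell(y_1)+\ell(u))$. The sign in Theorem \ref{factor} turns this
into $HR(n-n_0-1)$, whatever $u$ is. Thus $\VC(B'D')$ satisfies $HR(n-n_0-1)$
for all $\tau>0$. (If $y_1=1$ then $B'=0$.)

By Steps 1 and 2, Proposition \ref{flow} applies with
$q=\la e^\Lambda-,-\ra$ and $L=\lambda_1$. Taking $\tau=1$ completes the
induction.
\end{proof}

\subsection{The local statement}
Keep $B$ as in \eqref{product} and let $\g\in\hg$ be arbitrary. Put
\[
\eta=\lambda_1+\dots+\lambda_{k-1},\qquad\lambda=\lambda_k,\qquad
\theta(w)=\la w\lambda,\g\ra.
\]
For $c\in\RM$ set $B\{c\}=B^!_{\theta\le c}/B^!_{\theta<c}$. Theorem
\ref{local} is the case $k=1$ of part (2) below.

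\begin{thm}\label{general}
\begin{enumerate}
\item The module $B\{c\}$ is graded free, and $B\{c\}|_\g$ is identified with
the generalised $c$-eigenspace of $\lambda$ on $B|_\g$. With its degree
filtration it satisfies $HR(n)$ for the form
$\la e^{\eta+\tau\lambda}-,-\ra$, for all $\tau\gg0$.
\item If $\g$ is regular at $x$, then $B_x^\g$ is graded free and
$B_x^\g|_\g$ satisfies $HR(n)$ for the form $\la e^\eta-,-\ra^x$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $X=\supp B$. Choose a regular $\g'$ so close to $\g$ that every root
$\alpha_t$ with $X\cap tX\neq\emptyset$ and $\la\alpha_t,\g\ra\ne0$ has the
same sign on $\g'$ as on $\g$. Order $X$ by decreasing $\theta$, breaking ties
first by decreasing $\la w\lambda,\g'\ra$ and then arbitrarily. By
\eqref{edge} this order is $\g'$-admissible.

By Proposition \ref{free}, $B$ has a homogeneous basis obtained by lifting
bases of the $B_w^{\g'}$ to $B^!_{\succeq w}$. Each of $B^!_{\theta\le c}$ and
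$B^!_{\theta<c}$ is spanned by a subset of this basis, so $B\{c\}$ is free.

On $V=B|_\g$ the operator $\lambda$ is triangular in this basis, with diagonal
entry $\theta(w)$ at the vectors attached to $w$. So its eigenvalues are real,
and $V_{\le c}=B^!_{\theta\le c}|_\g$. The identification $V_c=B\{c\}|_\g$
then matches the filtration of Proposition \ref{limit} with the degree
filtration. By Theorem \ref{equivariant}, that proposition applies with
$q=\la e^\eta-,-\ra$ and $L=\lambda$. This proves (1).

For (2) we may assume $x\in X$. Put $c=\theta(x)$. We have
$B_x^\g=B_x^{\g'}$, which is free. By \eqref{edge}, no element $tx\in X$ has
$\theta(tx)=c$. So the order remains admissible if we move $x$ to the first
position, or to the last position, among the elements with $\theta=c$.

Consider the map $B\{c\}\to B_x$ given by $b\mapsto b_x$, and let $M'$ be its
kernel. Placing $x$ first shows that its image is $B_x^\g$. Placing $x$ last
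shows that the submodule
\[
M=B^!_{\{x\}\cup\{\theta<c\}}/B^!_{\theta<c}
\]
maps isomorphically onto $B_x^\g$. Hence $B\{c\}=M\oplus M'$ as graded
modules, and $V_c=M|_\g\oplus M'|_\g$ as filtered spaces.

Since $f_+(\g)\neq0$, the inclusion $B_x^!\subset M$ is an isomorphism at
$\g$. The image of $B_x^!$ in $V$ is stable under $\eta$, and $\lambda$ acts
on it by $c$. So this image is the subspace $M|_\g$ of $V_c$. For $a\in B_x^!$
and $b\in B^!_{\theta\le c}$ we have, at $\g$,
\[
\la e^{\eta+\tau\lambda}a,b\ra=e^{\tau c}\,\la e^\eta a,b_x\ra^x.
\]
The left hand side is unchanged if $b$ is replaced by its component in $V_c$.
Thus $M|_\g$ is orthogonal to $M'|_\g$, and the form on $M|_\g=B_x^\g|_\g$ is
a positive multiple of $\la e^\eta-,-\ra^x$. Now (2) follows from (1) by
passing to an orthogonal summand.
\end{proof}

\subsection{Ordinary stalks}
\begin{proof}[Proof of Theorem \ref{ordinary}]
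In a homogeneous basis of $B_x$, replacing $\g$ by $-\g$ changes the Gram
matrix only by a global sign and by signs of basis vectors. So we may assume
that $m=n_-$.

Let $tx\le y$ and $\pg=(\alpha_t)$. By Lemma \ref{loc}, we have
$(B_x^!)_\pg=\alpha_t(B_x)_\pg$ if $\alpha_t\notin\Psi_{x,y}$, whereas
\[
\alpha_t(B_x)_\pg\subsetneq(B_x^!)_\pg\subsetneq(B_x)_\pg\qquad
\text{if }\alpha_t\in\Psi_{x,y}.
\]
Let $p$ be the product of those $\alpha_t\notin\Psi_{x,y}$ with $tx\le y$ and
$\la\beta_{x,t},\g\ra<0$. Let $f$ be the product of the $m$ roots of
$\Psi_{x,y}$ which are negative on $\g$. Put $M=p^{-1}B_x^\g$. By
\eqref{hyploc},
\[
fB_x\subset M\subset B_x,
\]
and both inclusions are strict if $m\geq1$.

As $f(\g)\ne0$ we have $M|_\g=B_x|_\g$. The degree filtration $G$ coming from
$M$ satisfies
\[
G_i\subset F_i\subset G_{i+2m}.
\]
By Theorem \ref{local}, $G$ satisfies $HR(\ell(y))$ for one of $\pm q$. If
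$m=0$ then $G=F$, which proves (1).

Let $m\geq1$ and $v\in F_i\cap F_{i+2m-2}^\perp$. Then $v$ lies in
$G_{i+2m}\cap G_{i+2m-2}^\perp$, on which $q$ is definite. Also $q(v,v)=0$,
since $F_i\subset F_{i+2m-2}$. Hence $v=0$. This proves (3), and hard
Lefschetz for $m=1$.

Finally let $m=1$, so that $F_{i-2}\subset G_i\subset F_i$. Write $P_i^F$ and
$P_i^G$ for the subspaces $P_i$ of the two filtrations. Then
\[
G_i\cap F_{i-2}^\perp\subset P_i^F\cap P_i^G,\qquad
F_i\cap G_i^\perp\subset P_i^F\cap P_{i+2}^G.
\]
The graded rank of $M$ differs from those of $fB_x$ and $B_x$. So
$G_i\neq F_{i-2}$ for some $i$, and $G_j\neq F_j$ for some $j$. Thus the first
space is non-zero for the index $i$, and the second for the index $j$. If $F$
satisfied $HR(\ell(y))$ for one of $\pm q$, the first inclusion would force
the global signs for $F$ and $G$ to agree, and the second would force them to
differ. This proves (2).
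\end{proof}

\section{A calculation in $\mathfrak{sl}_4$}\label{sec:example}

Let $W$ be of type $A_3$, with simple reflections $s,t,u$ and $su=us$. Take
$y=sutsu$ and $x=1$, and put
\[
\beta_1=\alpha_t,\quad\beta_2=\alpha_s+\alpha_t,\quad
\beta_3=\alpha_t+\alpha_u,\quad\beta_4=\alpha_s+\alpha_t+\alpha_u.
\]
By \cite[\S8.3]{W}, the stalk $B(y)_x$ has a basis $e_1,e_2$, in degrees $-5$
and $-3$, with Gram matrix
\[
\frac{1}{\alpha_s\alpha_u\beta_3\beta_4}
\begin{pmatrix}\dfrac{\beta_1+\beta_4}{\beta_1\beta_2}&1\\[2ex]
1&-\alpha_u\end{pmatrix}.
\]
Its determinant is $-1/(\alpha_s^2\alpha_u^2\beta_1\beta_2\beta_3\beta_4)$, so
$\Psi_{x,y}=\{\beta_1,\beta_2,\beta_3,\beta_4\}$ by Lemma \ref{loc}.

Hard Lefschetz for the stalk fails exactly where
$\beta_1+\beta_4=\beta_2+\beta_3$ vanishes. At a regular point of this
hyperplane two of the $\beta_i$ are positive and two are negative, so $m=2$.
This shows that Theorem \ref{ordinary} is sharp.

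Take $\g$ with $(\alpha_s,\alpha_t,\alpha_u)=(1,-2,3)$, which is such a point.
Here $f_+=\alpha_s\alpha_u\beta_3\beta_4$, and $B_x^\g$ consists of those
$b\in B_x$ with $f_+\la b,B_x\ra^x\subset R$. It has the basis $e_2$,
$\beta_1\beta_2e_1$, in degrees $-3$ and $-1$. At $\g$ the Gram matrix in this
basis is
\[
\begin{pmatrix}-1/2&1/3\\1/3&0\end{pmatrix}.
\]
The form is negative on $P_{-3}$ and positive on $P_{-1}$, which is $HR(5)$.
So at a point where the stalk fails hard Lefschetz, the hyperbolic stalk
satisfies the Hodge--Riemann relations.

\section{List of notation}

\begin{center}
\begin{tabular}{ll}
$M|_\g$, $F_i$ & fibre at $\g$ and its degree filtration, \S1.2\\
$HR(n)$, $P_i$ & Hodge--Riemann relations, primitive subspaces, \S1.2\\
$\beta_{x,t}$, $\Psi_{x,y}$ & signed roots at $x$, relevant roots, \S1.2\\
$B_x^\g$ & hyperbolic stalk, \S1.2\\
$\e_i$, $q_\tau$ & signs and weighted forms, \S\ref{sec:algebra}\\
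$B_x$, $B_x^!$, $B^!_Y$ & stalk, costalk, sections supported in $Y$,
\S\ref{sec:recall}\\
$H_w^\bullet(B)$ & multiplicity space, \S4.2
\end{tabular}
\end{center}

\end{document}
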